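\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\enc}{\mathrm{Enc}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\CONGEST}{\textsf{CONGEST}}

\title{Distributed edge coloring with $(2+\eps)\Delta$ colors\\ in $O(\log^* n)$ rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider deterministic distributed algorithms that color the edges of an $n$-node network of maximum degree $\Delta$. Such algorithms need $\Omega(\log^* n)$ rounds, and they need $\Omega(\log_\Delta n)$ rounds if they use fewer than $2\Delta-1$ colors. It has been open whether a palette of linear size can be obtained in $O(\log^* n)$ rounds, with no additional dependence on $\Delta$. We show that it can. For every constant $\eps>0$ and every $\Delta$, we compute a $(2+\eps)\Delta$-edge coloring in $O(\log^* n)$ rounds of the \CONGEST{} model. Neither the dependence on $n$ nor the constant $2$ can be improved. The best previous running time for $O(\Delta)$ colors was $\mathrm{poly}\log\Delta+O(\log^* n)$, even with messages of unbounded size. In the \LOCAL{} model we also solve $(2\Delta-1)$-edge coloring, and its list version, in $O(\log\Delta\cdot\log^*\Delta+\log^* n)$ rounds, where the previous bound was $O(\log^{12}\Delta+\log^* n)$. The algorithms grow out of the invertible functions that Bauwens and Zimand used for universal codes. An edge obtains a list of candidates from its label alone, each endpoint approves a majority of them, and the edge keeps a candidate approved by both. Local computation is unrestricted, as is standard in both models.
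\end{abstract}

\section{Introduction}

In \emph{distributed edge coloring}, the nodes of a network must color its links so that links with a common endpoint get different colors. The nodes communicate with their neighbors in synchronous rounds, and so after a few rounds each of them has seen only a small part of the network. An algorithm is judged by the number of colors and by the number of rounds. Both are expressed in terms of the number of nodes $n$ and the maximum degree $\Delta$.

Each of the two parameters has a known barrier, which is present already when $\Delta$ is fixed.
\begin{itemize}
\item[--] \emph{Rounds.} If the number of colors depends only on $\Delta$, then $\Omega(\log^* n)$ rounds are needed, even on cycles~\cite{Lin92}.
\item[--] \emph{Colors.} The sequential greedy algorithm uses $2\Delta-1$ colors. With a single color less, deterministic algorithms need $\Omega(\log_\Delta n)$ rounds~\cite{CHLPU18}.
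\end{itemize}
Linial~\cite{Lin92} reached the first barrier, but with $O(\Delta^2)$ colors. A long line of work has obtained $O(\Delta)$ colors in $f(\Delta)+O(\log^* n)$ rounds for smaller and smaller functions $f$, and the best of them is polylogarithmic~\cite{BBKO22}. The question is whether the term $f(\Delta)$ is needed at all. We show that it is not, even for palettes that come arbitrarily close to the second barrier.

\begin{theorem}[Main result, informal statement]\label{t:informal}
There are deterministic distributed algorithms that color the edges of every graph
\begin{itemize}
\item[(a)] with $(2+\eps)\Delta$ colors in $O(\log^* n)$ rounds, for every constant $\eps>0$, using short messages;
\item[(b)] with $2\Delta-1$ colors in $O(\log\Delta\cdot\log^*\Delta+\log^* n)$ rounds.
\end{itemize}
\end{theorem}

The constant hidden in (a) does not depend on $\Delta$. Together with the two barriers, this determines the constants $c\neq 2$ for which $c\Delta$ colors can be obtained in $O(\log^* n)$ rounds on all graphs: they are those larger than $2$. For exactly $2\Delta-1$ colors we do not remove the dependence on $\Delta$, but we reduce it from $\log^{12}\Delta$ to nearly $\log\Delta$.

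The starting point comes from coding theory. In the universal codes of Bauwens and Zimand~\cite{BZ20}, the encoder knows nothing about the channel. The decoder knows a list of suspects, and it recognizes each suspect from most of its fingerprints. In our setting an edge plays the encoder, and each of its endpoints plays a decoder whose suspects are the incident edges. The two endpoints have unrelated lists of suspects. Still, if each of them recognizes the edge from more than half of its fingerprints, then some fingerprint works for both, and this fingerprint can serve as a color. Used once, the idea gives $O(\Delta\log n)$ colors in a constant number of rounds. Most of the paper is about repeating it without accumulating losses.

\subsection{Definitions and results}\label{s:defs}

The network is a simple graph with $n$ nodes and maximum degree at most $\Delta$, where $2\le\Delta\le n$. The nodes know $n$ and $\Delta$ and have distinct identifiers of $O(\log n)$ bits. In one round, a node sends a message to each neighbor and performs an arbitrary computation. Messages have any length in the \LOCAL{} model and have $O(\log n)$ bits in the \CONGEST{} model. The inputs and outputs of an edge are held by both its endpoints. We assume that neighbors have exchanged their identifiers, which takes one round.

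Two edges are \emph{adjacent} if they share an endpoint, and $\deg(e)$ is the number of edges adjacent to $e$. A coloring is \emph{proper} if adjacent edges have different colors. In the \emph{list} version each edge $e$ has a set $L(e)$ of integers, from which its color must be taken. We write $[m]=\{1,\dots,m\}$. Logarithms are binary, and inside $O(\cdot)$ they are taken to be at least $1$, as is $\log^*$.

The precise forms of the two parts of Theorem~\ref{t:informal} are as follows.

\begin{theorem}\label{t:main}
For every $\eps\in(0,1]$ there is a deterministic \CONGEST{} algorithm that computes a proper edge coloring with at most $(2+\eps)\Delta$ colors in
\[
O(\eps^{-12}\log^*\Delta+\log^* n)
\]
rounds. For constant $\eps$ this is $O(\log^* n)$.
\end{theorem}

\begin{theorem}\label{t:list}
For every integer $\sigma$ with $1\le\sigma\le\Delta$ there is a deterministic \LOCAL{} algorithm that, given lists with $|L(e)|\ge\deg(e)+\sigma$, computes a proper edge coloring from these lists in
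\[
O\big(\log(2\Delta/\sigma)\cdot\log^*\Delta+\log^* n\big)
\]
rounds. There is no restriction on the range of the colors.
\end{theorem}

Since $\deg(e)\le 2\Delta-2$, the choice $\sigma=1$ and $L(e)=[2\Delta-1]$ gives Theorem~\ref{t:informal}(b). The choice $\sigma=\lceil\eps\Delta\rceil$ extends Theorem~\ref{t:main} to lists in the \LOCAL{} model, and there the factor $\eps^{-12}$ becomes $\log(2/\eps)$.

\begin{remark}
The algorithms use tables whose existence we prove by the probabilistic method. The tables do not depend on the graph, and all nodes find the same ones by exhaustive search. Both models allow this, but we do not claim that the local computation is efficient.
\end{remark}

\subsection{Related works and comparison with our results}\label{s:related}

The table lists deterministic algorithms whose dependence on $n$ is an additive $O(\log^* n)$. In it, $\eps>0$ is an arbitrary constant.

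\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{llll}
colors & rounds, besides $O(\log^* n)$ & model & reference\\ \hline
$O(\Delta^2)$ & none & \CONGEST & \cite{Lin92,Kuh09}\\
$O(\Delta^{1+\eps})$ & $O(\log\Delta)$ & \LOCAL & \cite{BE11}\\
$O(\Delta)$ & $O(\Delta^{\eps})$ & \CONGEST & \cite{BE11}\\
$(8+\eps)\Delta$ & $\mathrm{poly}\log\Delta$ & \CONGEST & \cite{BBKO22}\\
$(2+\eps)\Delta$ & none & \CONGEST & Theorem~\ref{t:main}\\ \hline
$2\Delta-1$ & $O(\Delta)$ & \LOCAL & \cite{PR01}\\
$2\Delta-1$ & $2^{O(\sqrt{\log\Delta})}$ & \LOCAL & \cite{Kuh20}\\
$2\Delta-1$ & $(\log\Delta)^{O(\log\log\Delta)}$ & \LOCAL & \cite{BKO20}\\
$2\Delta-1$ & $O(\log^{12}\Delta)$ & \LOCAL & \cite{BBKO22}\\
$2\Delta-1$ & $O(\log\Delta\cdot\log^*\Delta)$ & \LOCAL & Theorem~\ref{t:list}
\end{tabular}
\end{center}

The closest results are those of Balliu, Brandt, Kuhn and Olivetti~\cite{BBKO22}, which also cover lists with colors from a range of size $\mathrm{poly}(\Delta)$. Their algorithms repeatedly split the graph and the palette in two, and so they go through $\Omega(\log\Delta)$ levels. We do not split the palette. To our knowledge, even $\Delta^{1.99}$ colors were not known to be achievable in $O(\log^* n)$ rounds for all $\Delta$. Randomized algorithms reach $O(\log^* n)$ rounds with $2\Delta-1$ colors when $\Delta\ge\log^{1+\Omega(1)}n$~\cite{EPS15,HN21}, whereas Theorem~\ref{t:main} has no condition on $\Delta$. There are deterministic algorithms that go below $2\Delta-1$ colors, such as the recent one in~\cite{BMV26}, but the second barrier applies to them.

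\medskip
We turn to the sources of the technique. Invertible functions were introduced in~\cite{BZ23} and applied to channel coding in~\cite{BZ20}, where they are obtained from matchings in condenser graphs. From~\cite{BZ20} we take the division of work between an encoder that is the same for all instances and decoders that know their instance. That two majorities must intersect has been exploited with expanders before, in nonblocking networks~\cite{BP73,FFP88} and in simulations of shared memory~\cite{UW87}. Expanders have also been used for online edge coloring with little memory~\cite{GS24}, and Fuchs and Kuhn~\cite{FK26} use them to shrink the color space in distributed vertex coloring.

The overall shape of our algorithm follows Fraigniaud, Heinrich and Kosowski~\cite{FHK16}; see also~\cite{MT20} and the round elimination technique~\cite{Bra19}. They replace colors by sets of colors, then by sets of such sets, and so on, until the problem can be solved without communication. Their conflicts involve two variables at a time, and their lists must be at least quadratic in the degree. The new ingredient here is Lemma~\ref{l:lift}, which performs such a replacement for a constraint on \emph{all} edges at a node. This is what allows lists of linear size. The potential in its proof is a weighted conditional probability, in the spirit of Brandt, Maus and Uitto~\cite{BMU19}, who fix the edges at a node one after another. Our notion of sparsity is a weighted form of the ``small'' families of Talagrand~\cite{Tal10}. Finally, the partition in Lemma~\ref{l:classes} is due to Kuhn~\cite{Kuh09}, and the halving of degrees in Section~\ref{s:prooflist} is standard~\cite{FHK16,Kuh20}.

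\section{Satisfying sparse constraints}\label{s:sparse}

This section gives a general algorithm for assigning values to the edges so that every node avoids a sparse set of forbidden patterns. Colorings are derived from it in Section~\ref{s:coloring}. By a \emph{labeling with $N$ labels} we mean an auxiliary proper edge coloring with colors in $[N]$.

\subsection{Proof overview}\label{s:overview}

We first show the idea in its simplest form. Following~\cite{BZ20}, a function $F\colon[N]\times[D]\to[M]$ is \emph{$(t,\delta)$-invertible} if for every $S\subseteq[N]$ of size at most $2^t$ there is a function $g_S$ such that $\Pr_\rho[g_S(F(x,\rho))=x]\ge1-\delta$ for all $x\in S$.

\begin{proposition}[Invertible function $\to$ edge coloring]\label{p:warmup}
If $F\colon[N]\times[D]\to[M]$ is $(\log\Delta,1/3)$-invertible, then a labeling with $N$ labels can be turned in one \LOCAL{} round into a proper edge coloring with $M$ colors.
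\end{proposition}

\begin{proof}
Consider a node $v$, and let $S$ be the set of labels of its edges. For the edge with label $x$, node $v$ approves those $\rho$ for which $g_S(F(x,\rho))=x$. Each endpoint of an edge approves at least two thirds of $[D]$. They exchange these sets, take the least $\rho$ approved by both, and color the edge with $F(x,\rho)$. The function $g_S$ recovers the label of every edge at $v$ from its color, so these colors are distinct.
\end{proof}

Take for $D$ a multiple of $3$ with $D\ge\log N+2$, and let $M=64D\Delta$. By a union bound, some $F$ maps every set of $s\le\Delta$ labels onto at least $2Ds/3$ values, and Hall's theorem shows that such an $F$ is invertible. Thus one round takes us from $N$ to $O(\Delta\log N)$ colors. To get the constant $2+\eps$, however, we must extend partial colorings. The edges then have different sets of available colors, and a proper labeling is no longer a strong enough intermediate result.

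We therefore let the intermediate results be arbitrary constraints, and we work backwards from the goal. Suppose that each node wants the values of its edges to satisfy some constraint $B$. Give each edge $D$ candidate values, and let $B^+$ be a constraint on the candidates under which the node can \emph{veto} a few candidates of each edge so that \emph{every} choice among the others satisfies $B$. Once $B^+$ holds at all nodes, it is enough for the endpoints of each edge to agree on a candidate that neither has vetoed.

\smallskip
In \emph{Step 1} (Section~\ref{s:lift}) we show that if $B$ is sparse, then $B^+$ can be made exponentially sparser.

\smallskip
In \emph{Step 2} (Section~\ref{s:universal}) we show that very sparse constraints are satisfied by a universal encoder, which sees only the label of an edge.

\smallskip
After applying Step 1 a log-star number of times we can apply Step 2. The algorithm (Section~\ref{s:algorithm}) goes through this chain in the opposite direction.

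\subsection{Sparse constraints}

\begin{definition}\label{d:sparse}
Let $\Omega$ be a finite nonempty set and let $d\ge1$. A \emph{pattern} is a pair $(S,z)$ with $\emptyset\ne S\subseteq[d]$ and $z\in\Omega^S$. A \emph{constraint of arity $d$ over $\Omega$} is a set $B$ of patterns. A tuple $x\in\Omega^d$ \emph{satisfies} $B$ if $(S,x_S)\notin B$ for every $S$, where $x_S$ is the restriction of $x$ to $S$. The constraint is \emph{$\lambda$-sparse} if
\begin{equation}\label{e:sparse}
\sum_{(S,z)\in B}\frac{(\lambda d)^{|S|}}{|S|!}\cdot|\Omega|^{-|S|}\;<\;1 .
\end{equation}
\end{definition}

A $\lambda$-sparse constraint is also $\lambda'$-sparse for $0<\lambda'\le\lambda$. We will check sparsity as follows. Suppose that for each $S$ of size $s$, a uniformly random $z\in\Omega^S$ has $(S,z)\in B$ with probability at most $p_s$. Since $\binom ds\le(\ee d/s)^s$ and $s!\ge(s/\ee)^s$, the sum in~\eqref{e:sparse} is at most
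\begin{equation}\label{e:test}
\sum_{s=1}^d\Big(\frac{\ee^2\lambda d^2}{s^2}\Big)^{s}p_s .
\end{equation}

Let $\mcT$ be a finite nonempty set of constraints over the same $\Omega$, possibly with different arities. In a \emph{system of type $\mcT$}, each node holds some constraints from $\mcT$, and each of them is applied to a tuple of distinct edges incident to that node. We require that at each endpoint of an edge, at most two of the constraints involve this edge. A \emph{solution} gives every edge a value in $\Omega$ so that all these constraints are satisfied. All nodes know $\mcT$, but a node does not know which constraints the others hold.

\begin{theorem}\label{t:solver}
Suppose that all constraints in $\mcT$ are $2^{11}$-sparse. Given a labeling with $N$ labels, every system of type $\mcT$ can be solved deterministically in $O(\log^*(N|\mcT|))$ rounds, with messages of $O(\log\log(N|\mcT|))$ bits.
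\end{theorem}

\subsection{Construction of sparser constraints from sparse ones}\label{s:lift}

We view $x\in(\Omega^D)^d$ as a matrix. Row $i$ contains the candidates of the $i$-th edge, and $x_{i,a}$ is the candidate in \emph{position} $a\in[D]$.

\begin{lemma}[Sparse $\to$ exponentially sparser]\label{l:lift}
Let $2\le q\le D$ be integers, and let $B$ be a $2D$-sparse constraint of arity $d$ over $\Omega$. There is a $2^{q-4}$-sparse constraint $B^+$ of arity $d$ over $\Omega^D$ with the following property. If $x$ satisfies $B^+$, then there are sets $A_1,\dots,A_d\subseteq[D]$, each of size greater than $D-q$, such that $(x_{1,a_1},\dots,x_{d,a_d})$ satisfies $B$ for all $a_1\in A_1,\dots,a_d\in A_d$.
\end{lemma}

\begin{proof}
Let $\lambda=2D$, and for $0\le k\le t\le d$ put
\[
w(t,k)=\prod_{j=k+1}^{t}\frac{\lambda d}{j}.
\]
Thus $w(t,0)=(\lambda d)^t/t!$ and $w(t,t)=1$.

\medskip\noindent
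\emph{The potential.} Fix a matrix $x$ and a set $H\subseteq[d]$. An \emph{approval} for $H$ is a family $A=(A_i)_{i\in H}$ of subsets of $[D]$, each of size greater than $D-q$. For $\omega\in\Omega$ let
\[
\nu_i(\omega)=\begin{cases}\#\{a\in A_i: x_{i,a}=\omega\}&\text{if }i\in H,\\ 1/|\Omega|&\text{if }i\notin H,\end{cases}
\]
and define
\[
\Phi(H,A)=\sum_{(S,z)\in B}w(|S|,|S\cap H|)\prod_{i\in S}\nu_i(z_i).
\]
We call $H$ \emph{good} if $\Phi(H,A)<1$ for some approval $A$. This depends only on the rows of $x$ in $H$. The empty set is good, because its potential is the sum in~\eqref{e:sparse}. We call $U\subseteq[d]$ \emph{critical} if it is not good but all its proper subsets are good. This depends only on $x_U$, so we can define
\[
B^+=\{(U,x_U): U\text{ is critical for }x\}.
\]

Suppose that $x$ satisfies $B^+$. Then $[d]$ is good, since otherwise a minimal set that is not good would be critical. Take an approval with $\Phi([d],A)<1$. As $w(t,t)=1$, this potential counts the ways to choose a pattern $(S,z)\in B$ and positions $a_i\in A_i$, $i\in S$, with $x_{i,a_i}=z_i$. The count is therefore $0$, and the sets $A_i$ are as required.

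\medskip\noindent
\emph{Critical sets are rare.} Fix $U\subseteq[d]$ of size $s\ge1$, let $\theta=s/(2d)$, and choose the entries of $x_U$ uniformly and independently. We show that
\begin{equation}\label{e:critical}
\Pr[U\text{ is critical}]\le\theta^{qs}.
\end{equation}
The idea is to expose the entries gradually. As long as some row has fewer than $q$ exposed entries, a critical $U$ must contain further entries that make the potential unexpectedly large.

A \emph{state} is a family $R=(R_i)_{i\in U}$ of subsets of $[D]$ with $|R_i|\le q$. Let
\[
H(R)=\{i\in U:|R_i|=q\},\qquad r(R)=\sum_{i\in U}(q-|R_i|).
\]
The entry $x_{i,a}$ is \emph{exposed} in $R$ if $a\in R_i$ or $i\in H(R)$. Inequality~\eqref{e:critical} is the case of the next claim in which all $R_i$ are empty.

\begin{claim*}
For every state $R$ and every assignment $\xi$ of values to the entries exposed in $R$, we have $\Pr[U\text{ is critical}\mid\xi]\le\theta^{r(R)}$.
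\end{claim*}

We use induction on $r=r(R)$. For $r=0$ there is nothing to prove. Let $r>0$, so that $H=H(R)$ is a proper subset of $U$. The rows in $H$ are entirely exposed, and hence $\xi$ determines whether $H$ is good. If it is not good, then $U$ is not critical and we are done. Otherwise, fix an approval $A$ for $H$ with $\Phi(H,A)<1$, and let $\nu_i$ be the corresponding functions. For $T\subseteq U\setminus H$ and $y\in\Omega^T$ define
\[
\varphi_T(y)=\sum_{\substack{(S,z)\in B\\ S\cap(U\setminus H)=T,\ z_T=y}} w(|S|,|S\cap U|)\prod_{i\in S\setminus T}\nu_i(z_i).
\]
These functions are nonnegative and are determined by $\xi$ and $A$. Let $\bar\varphi_T$ be the average of $\varphi_T$ over $\Omega^T$. For $T=\emptyset$ the function is just a number $\varphi_\emptyset$.

If $S\cap(U\setminus H)=T$, then $|S\cap H|+|T|=|S\cap U|\le s$, and so
\[
w(|S|,|S\cap H|)\ge(\lambda d/s)^{|T|}\,w(|S|,|S\cap U|).
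\]
Grouping the patterns by $T$, we get
\[
1>\Phi(H,A)\ge\varphi_\emptyset+\sum_{T\ne\emptyset}(\lambda d/s)^{|T|}\,\bar\varphi_T .
\]
Hence $m=1-\varphi_\emptyset$ is positive, and
\begin{equation}\label{e:expected}
\sum_{T\ne\emptyset}(\lambda d/s)^{|T|}\,\bar\varphi_T\le m .
\end{equation}

Next, extend $A$ to an approval $A'$ for $U$ by setting $A'_i=[D]\setminus R_i$ for $i\in U\setminus H$. This is allowed, because $|R_i|<q$ for these $i$. For $a\in\prod_{i\in T}A'_i$ write $x_{T,a}=(x_{i,a_i})_{i\in T}$. The same grouping gives
\[
\Phi(U,A')=\varphi_\emptyset+\sum_{T\ne\emptyset}\ \sum_{a\in\prod_{i\in T}A'_i}\varphi_T(x_{T,a}).
\]
If $U$ is critical, then $\Phi(U,A')\ge1$, and so the double sum is at least $m$. Denoting by $I$ the indicator of the event that $U$ is critical, we have in all cases
\begin{equation}\label{e:indicator}
I\le\frac1m\sum_{T\ne\emptyset}\ \sum_{a\in\prod_{i\in T}A'_i}\varphi_T(x_{T,a})\cdot I .
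\end{equation}

Consider one term $(T,a)$, and let $R'$ be the state obtained by adding $a_i$ to $R_i$ for each $i\in T$. Then $r(R')=r-|T|$. The entries exposed in $R'$ include those exposed in $R$ and those of $x_{T,a}$. We condition on all of them and apply the induction hypothesis, which gives
\[
\mathbb E[\varphi_T(x_{T,a})\cdot I\mid\xi]\le\theta^{r-|T|}\,\mathbb E[\varphi_T(x_{T,a})\mid\xi]=\theta^{r-|T|}\,\bar\varphi_T .
\]
The equality holds because no entry of $x_{T,a}$ is exposed in $R$. For each $T$ there are at most $D^{|T|}$ choices of $a$, and $D/\theta=\lambda d/s$. Therefore, by~\eqref{e:indicator} and~\eqref{e:expected},
\[
\mathbb E[I\mid\xi]\le\frac{\theta^r}{m}\sum_{T\ne\emptyset}(D/\theta)^{|T|}\,\bar\varphi_T\le\theta^r .
\]
This proves the claim.

\medskip\noindent
\emph{Sparsity of $B^+$.} We apply~\eqref{e:test} with $2^{q-4}$ in place of $\lambda$, and with $p_s=(s/(2d))^{qs}$ from~\eqref{e:critical}. Since $q\ge2$, the sum is
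\[
\sum_{s=1}^d\Big(\frac{\ee^2}{16}\Big(\frac sd\Big)^{q-2}\Big)^s\le\sum_{s=1}^d\Big(\frac{\ee^2}{16}\Big)^s<1 .\qedhere
\]
\end{proof}

\subsection{Construction of a universal encoder for very sparse constraints}\label{s:universal}

\begin{lemma}[Very sparse $\to$ no communication]\label{l:universal}
Suppose that all constraints in $\mcT$ are $\Lambda$-sparse, where $\Lambda\ge N|\mcT|$. There is a function $\enc\colon[N]\to\Omega$ such that for every $B\in\mcT$, say of arity $d$, and for all distinct $\alpha_1,\dots,\alpha_d\in[N]$, the tuple $(\enc(\alpha_1),\dots,\enc(\alpha_d))$ satisfies $B$.
\end{lemma}

\begin{proof}
Choose the values of $\enc$ uniformly and independently. The function fails only if there are $B\in\mcT$, a pattern $(S,z)\in B$ and distinct labels $\alpha_i$, $i\in S$, with $\enc(\alpha_i)=z_i$ for all $i\in S$. For a fixed $B$, this has probability at most
\[
\sum_{(S,z)\in B}\Big(\frac N{|\Omega|}\Big)^{|S|}\le\frac N\Lambda\sum_{(S,z)\in B}\Big(\frac\Lambda{|\Omega|}\Big)^{|S|}<\frac N\Lambda .
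\]
The first inequality uses $N\le\Lambda$ and $|S|\ge1$. The second follows from~\eqref{e:sparse}, because $d^{|S|}\ge|S|!$. Summing over $B\in\mcT$, the probability of failure is less than $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:solver}}\label{s:algorithm}

\emph{Parameters.} Let $\Lambda_0=N|\mcT|$. As long as $\Lambda_j>2^{11}$, define
\[
q_j=\lceil\log\Lambda_j\rceil+4,\qquad D_j=(2q_j)^2,\qquad\Lambda_{j+1}=2D_j .
\]
The sequence $\Lambda_j$ is strictly decreasing, since $8(i+4)^2\le2^{i-1}$ for all $i\ge12$. Moreover, $\Lambda_{j+2}\le\log\Lambda_j$ whenever $\Lambda_j$ exceeds an absolute constant. Hence the first index $h$ with $\Lambda_h\le2^{11}$ satisfies $h=O(\log^*\Lambda_0)$.

Let $\Omega_h=\Omega$, and let $B_h=B$ for each $B\in\mcT$. Then $B_h$ is $\Lambda_h$-sparse. For $j=h-1,\dots,0$, let $\Omega_j=(\Omega_{j+1})^{D_j}$, and let $B_j$ be obtained from the $2D_j$-sparse constraint $B_{j+1}$ by Lemma~\ref{l:lift} with $q=q_j$. It is $\Lambda_j$-sparse, because $2^{q_j-4}\ge\Lambda_j$. Lemma~\ref{l:universal}, applied to the constraints $B_0$, yields a function $\enc\colon[N]\to\Omega_0$. All these objects depend only on $N$ and $\mcT$, so all nodes can compute the same ones.

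\medskip\noindent
\emph{The algorithm.} We maintain the following invariant for $j=0,\dots,h$. Every edge has a value in $\Omega_j$ that is known to both endpoints, and whenever a node holds $B$ on a tuple of edges, their values satisfy $B_j$.

For $j=0$, the edge with label $\alpha$ takes the value $\enc(\alpha)$. Edges at the same node have distinct labels, so the invariant holds. To pass from $j$ to $j+1$, we regard the value of an edge as $D_j$ candidates from $\Omega_{j+1}$, arranged in a square array with side $2q_j$.
\begin{enumerate}
\item For each constraint that it holds, a node finds sets $A_i$ as in Lemma~\ref{l:lift}. It \emph{vetoes} the positions of the $i$-th edge that lie outside $A_i$. An edge is in at most two constraints of this node, so the node vetoes fewer than $2q_j$ of its positions.
\item On each edge, the endpoint with the smaller identifier names a row of the array in which it has vetoed nothing.
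\item The other endpoint names a position in this row that it has not vetoed. The candidate in this position is the new value of the edge.
\end{enumerate}
Neither endpoint has vetoed the chosen position, so Lemma~\ref{l:lift} gives the invariant for $j+1$. For $j=h$ the invariant says that we have a solution. The algorithm takes $2h$ rounds. The values themselves are never sent, and each message has $O(\log q_0)=O(\log\log(N|\mcT|))$ bits. \qed

\section{Edge colorings from sparse constraints}\label{s:coloring}

We first recall how to partition the edges into subgraphs of small degree. We then express the absence of color conflicts by a sparse constraint, and prove the two main theorems.

\subsection{Classes and labels}

\begin{lemma}[\cite{Kuh09}]\label{l:classes}
For every $k\ge1$, the edges of a graph of maximum degree at most $b$ can be partitioned in one round, with messages of $O(\log k)$ bits, into at most $k^2$ classes of maximum degree at most $2\lceil b/k\rceil$.
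\end{lemma}

\begin{proof}
Each node divides its edges into groups numbered $1,\dots,k$, of size at most $\lceil b/k\rceil$. The class of an edge is the set $\{i,j\}$ of the numbers that it gets at its endpoints. At any node, the edges of class $\{i,j\}$ lie in the groups $i$ and $j$.
\end{proof}

For $k=b=\Delta$, every class is a disjoint union of paths and cycles. Their edges can be properly $3$-colored in $O(\log^* n)$ \CONGEST{} rounds~\cite{CV86,GPS88}, for all classes in parallel. This gives a labeling with
\[
N=3\Delta^2
\]
labels. Both algorithms below start by computing it, and they use it for all subgraphs. No other step has a running time that depends on $n$.

\subsection{A sparse constraint that yields private colors}

We regard a list of $\ell$ distinct colors as an injective function $L$ on $[\ell]$. A value $z\in[\ell]^D$ then describes $D$ candidate colors $L(z_1),\dots,L(z_D)$.

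\begin{lemma}\label{l:private}
Let $D\ge4$, and let $L_1,\dots,L_d$ be lists of $\ell\ge300D^2d$ colors each. There is a $2^{11}$-sparse constraint $B$ of arity $d$ over $[\ell]^D$ with the following property. If $z$ satisfies $B$, then there are sets $P_1,\dots,P_d\subseteq[D]$, each of size at least $D-3$, such that
\[
L_i(z_{i,a})\ne L_j(z_{j,b})\qquad\text{for all }i\ne j,\ a\in P_i,\ b\in P_j .
\]
The constraint depends only on $d$, $\ell$, $D$ and on which of the $d\ell$ list entries are equal.
\end{lemma}

\begin{proof}
The \emph{color} of position $(i,a)$ is $L_i(z_{i,a})$. For $i\in S$, this position is \emph{shared in $S$} if some position $(j,b)$ with $j\in S\setminus\{i\}$ has the same color. Let $B$ consist of the patterns $(S,z)$ in which every $i\in S$ has at least $4$ positions that are shared in $S$.

Suppose that $z$ satisfies $B$, and start with $S=[d]$. Some $i\in S$ has at most $3$ positions shared in $S$. Let $P_i$ consist of its other positions, remove $i$ from $S$, and repeat. If $i$ is removed before $j$, then the colors at the positions in $P_i$ do not occur among the candidates of $j$. So the sets $P_i$ are as required.

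To check sparsity, fix $S$ of size $s$ and draw its $Ds$ positions one by one. If $(S,z)\in B$, then at least $4s$ positions have a color that occurs more than once. Hence at least $2s$ positions repeat the color of an earlier position. Given the earlier ones, a position does so with probability at most $Ds/\ell$. Thus we may take
\[
p_s=\binom{Ds}{2s}\Big(\frac{Ds}{\ell}\Big)^{2s}\le\Big(\frac{\ee D^2s}{2\ell}\Big)^{2s}.
\]
For $\lambda=2^{11}$, the sum~\eqref{e:test} is at most
\[
\sum_{s=1}^d\Big(\frac{\ee^4\,2^{11}D^4d^2}{4\ell^2}\Big)^s\le\sum_{s=1}^d3^{-s}<1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:proofmain}

The palette has more than $2\Delta$ colors, so at every moment a clear majority of them is free at each node. We make this true also for the candidates of each edge. Then the endpoints can agree on a free color without telling each other which colors they have used.

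Let
\[
M=\lfloor(2+\eps)\Delta\rfloor,\qquad\gamma=\eps/10,\qquad D=\lceil16/\gamma^2\rceil,\qquad k=600D^2=O(\eps^{-4}).
\]
If $\Delta<k$, we go through the $3\Delta^2$ labels and color greedily from $[2\Delta-1]$. The edges with a given label form a matching, and their endpoints exchange their used colors in $O(\Delta)$ rounds. This takes $O(\Delta^3)=O(\eps^{-12})$ rounds in total.

Now assume that $\Delta\ge k$. Then $\eps\Delta\ge2$, so $M\ge(2+\eps/2)\Delta$, and
\begin{equation}\label{e:half}
\frac\Delta M\le\frac12-\frac{\eps}{8+2\eps}\le\frac12-\gamma .
\end{equation}
By Lemma~\ref{l:classes}, we partition the edges into at most $k^2$ classes of maximum degree at most $d=2\lceil\Delta/k\rceil\le4\Delta/k$. Note that $300D^2d\le2\Delta\le M$. We color the classes one after another from the palette $[M]$.

\medskip\noindent
\emph{The constraints.} Consider the current class, and let $Y_v$ be the set of colors already used at node $v$. Each edge $e$ of the class is to get a value $z_e\in\Omega=[M]^D$. Node $v$ holds the following constraints.
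\begin{enumerate}
\item On the tuple of its edges in the class, if there are any, it holds the constraint of Lemma~\ref{l:private}, with $\ell=M$ and all lists equal to the identity on $[M]$.
\item On each of these edges, it holds the constraint of arity $1$ that forbids the values with at least $(1-\gamma)D/2$ entries in $Y_v$.
\end{enumerate}
The first constraint is $2^{11}$-sparse by Lemma~\ref{l:private}. For the second, $|Y_v|\le\Delta$, so by~\eqref{e:half} and Hoeffding's inequality a random value is forbidden with probability at most
\[
\exp(-2(\gamma/2)^2D)\le\ee^{-8}<2^{-11}.
\]
For arity $1$ this is exactly $2^{11}$-sparsity.

Every edge is in two constraints at each endpoint. The set $\mcT$ of all constraints that can arise in this way has at most $d+2^M$ elements. Thus Theorem~\ref{t:solver} finds a solution in $O(\log^*\Delta)$ rounds, with messages of $O(\log\Delta)$ bits.

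\medskip\noindent
\emph{The colors.} Node $v$ computes for its edges the sets $P_e$ from Lemma~\ref{l:private}. It approves position $a$ of edge $e$ if $a\in P_e$ and $z_{e,a}\notin Y_v$. The number of positions of $e$ that it does not approve is less than
\[
3+(1-\gamma)D/2\le D/2 .
\]
So some position is approved by both endpoints. They exchange their approved sets in at most $D$ rounds, take the first common position $a$, and color $e$ with $z_{e,a}$. At each endpoint $v$, this color differs from the earlier colors because it is not in $Y_v$. It differs from the other new colors at $v$ by Lemma~\ref{l:private}.

All classes together take $k^2\cdot O(\log^*\Delta+D)=O(\eps^{-10}\log^*\Delta)$ rounds. Adding the $O(\log^* n)$ rounds for the labeling, we obtain the theorem. \qed

\subsection{Proof of Theorem~\ref{t:list}}\label{s:prooflist}

We first handle lists that are longer than the degree by a large constant factor.

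\begin{proposition}\label{p:long}
Consider a subgraph of maximum degree at most $d\le\Delta$ in which each edge has a list of at least $15000d$ colors. Given the labeling with $3\Delta^2$ labels, its edges can be properly colored from their lists in $O(\log^*\Delta)$ rounds.
\end{proposition}

\begin{proof}
Each edge keeps the $\ell=15000d$ smallest colors of its list, in increasing order. Let $D=7$, so that $\ell\ge300D^2d$. Each node holds the constraint of Lemma~\ref{l:private} for the lists of its edges. This constraint is determined by its arity and by an equivalence relation on at most $d\ell$ entries. So all such constraints belong to a set $\mcT$ of size at most $d\,(d\ell)^{d\ell}=2^{\mathrm{poly}(\Delta)}$, which does not depend on the colors.

Theorem~\ref{t:solver} finds a solution in $O(\log^*\Delta)$ rounds. Each endpoint of an edge $e$ then computes a set $P_e$ that contains at least $4$ of the $7$ positions. The two sets intersect, and $e$ takes the color at the first common position. The coloring is proper by Lemma~\ref{l:private}.
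\end{proof}

We now prove the theorem. During the algorithm, the \emph{remaining degree} of an uncolored edge is the number of uncolored edges adjacent to it. Its \emph{remaining list} is its list without the colors of adjacent edges. When an adjacent edge is colored, the remaining degree drops by one and the remaining list loses at most one color. Hence, at all times,
\begin{equation}\label{e:slack}
|\text{remaining list}|\ \ge\ \text{remaining degree}+\sigma .
\end{equation}

Let $k=120000$. The algorithm works in phases. A phase starts with an integer bound $b$ on all remaining degrees, and initially $b=2\Delta-2$.

Suppose that $b\ge k$. Each node has at most $b+1$ uncolored edges. By Lemma~\ref{l:classes}, we partition the uncolored edges into at most $k^2$ classes of maximum degree at most
\[
d=2\lceil(b+1)/k\rceil\le4b/k .
\]
Note that $d\le\Delta$ and $15000d\le b/2$. We go through the classes one after another. In the turn of a class, the endpoints of its edges exchange their used colors. The edges of the class whose remaining lists have at least $b/2$ colors are then colored from these lists by Proposition~\ref{p:long}. Since $k$ is a constant, the phase takes $O(\log^*\Delta)$ rounds.

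An edge that is still uncolored had fewer than $b/2$ remaining colors in its turn. By~\eqref{e:slack}, its remaining degree was then less than $b/2-\sigma$, and it has not increased since. If $b\le2\sigma$, there is no such edge and we stop. Otherwise the next phase starts with the bound $\lfloor b/2\rfloor$. Thus there are $O(\log(2\Delta/\sigma))$ phases.

If we reach a bound $b<k$, then the line graph of the uncolored edges has constant maximum degree. Linial's algorithm~\cite{Lin92} turns a proper $N$-coloring of a graph of maximum degree $k$ into a proper $O(k^2)$-coloring in $O(\log^* N)$ rounds. We apply it to the labeling, go through the constantly many resulting colors, and color greedily, which is possible by~\eqref{e:slack}. This takes $O(\log^*\Delta)$ more rounds. Adding the time for the labeling, we obtain the theorem. \qed

\section{Final comments}

Theorem~\ref{t:main} shows that any constant fraction of extra colors makes the degree irrelevant for the round complexity of edge coloring. We have not determined what happens at exactly $2\Delta-1$ colors. There, Theorem~\ref{t:list} leaves a term $\log\Delta\cdot\log^*\Delta$, and we have no lower bound that grows with $\Delta$. The factor $\log\Delta$ comes only from the halving of degrees, and it is natural to ask whether this factor is necessary.

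The proof of Theorem~\ref{t:list} needs long messages, because the endpoints of an edge must learn its remaining list. We avoided this in Theorem~\ref{t:main} by using that a clear majority of the palette is free at every node, and with $2\Delta-1$ colors this margin disappears. A \CONGEST{} version of Theorem~\ref{t:list} therefore seems to need another idea. It would also be useful to have explicit versions of Lemmas~\ref{l:lift} and~\ref{l:universal}, so that the local computation becomes efficient.

\end{document}
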